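\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The Schr\"odinger equation with a space-time noise:\\ renormalization and loss of mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask which Gaussian noises that are rough in space and vary in time can serve as the potential in the Schr\"odinger equation. On the torus, we construct a renormalized unitary propagator when the rate of scattering into high frequencies decays fast enough. We also give a criterion under which all the mass escapes at once to infinite frequency. The two results yield sharp thresholds, critical cases included. In dimension $d\ge2$, a spatial white noise whose modes relax at the rate $\jp{p}^z$, $z>0$, admits a propagator if and only if $|z-2|>d-2$. A fractional noise with $H_0>1/2$ admits one if and only if $2H_0+H_1+\dots+H_d>d+1$. Finally, we identify the limit, left open by Gu, of the equation on the line with a mollified space-time white noise. The solution tends weakly to zero at every positive time, with or without a cubic nonlinearity.
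\end{abstract}

\section{Introduction}

This paper is about the equation
\begin{equation}\label{eq:main}
i\partial_tu=-\Delta u+V(t,x)u,
\end{equation}
in which $V$ is a real Gaussian distribution. The product $Vu$ has no a priori meaning, so one smooths $V$, adds a constant if needed, and tries to remove the smoothing. We want to know when this produces a dynamics, and what happens when it does not.

Except in Theorem~\ref{thm:white}, we work on $\T^d=(\R/2\pi\Z)^d$ with the normalized Lebesgue measure. We write $\jp{p}=(1+|p|^2)^{1/2}$ and use the two orthonormal bases
\[
e_p(x)=e^{ip\cdot x},\qquad h_p(x)=\cos(p\cdot x)+\sin(p\cdot x),\qquad p\in\Z^d.
\]
The potential is
\begin{equation}\label{eq:V}
V(t,x)=\sum_pV_p(t)h_p(x),\qquad \E\{V_p(t)V_p(s)\}=\int_{[0,\infty)}e^{-\gamma|t-s|}\nu_p(d\gamma),
\end{equation}
where the $V_p$ are independent centered Gaussian processes. The measure $\nu_p\ge0$ describes the relaxation rates of the mode $p$. We assume that $\nu_p=\nu_{-p}$, which makes $V$ stationary in space, and that $\int(1+\gamma)^{-\vartheta}\nu_p(d\gamma)<\infty$ for some $\vartheta<1$. Static fields, Ornstein--Uhlenbeck fields, and fractional noises with temporal Hurst index above $1/2$ all have this form.

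\subsubsection*{The regularized propagator}

Let $\chi:\R^d\to[0,1]$ be even, compactly supported and continuous at the origin, with $\chi(0)=1$. For $N\in\mathbb N$, set
\[
\chi_N(p)=\chi(p/N),\qquad V_N=\sum_p\chi_N(p)V_ph_p.
\]
Given a real constant $c_N$, let $U_N(t,s)$ be the propagator of $-\Delta+V_N(t)+c_N$, and let $U_N(t)=U_N(t,0)$. The field $V_N$ may still be a distribution in time, but $\Phi=\int_0^tV_N$ is continuous. We define $U_N$ by the change of phase $u\mapsto e^{i\Phi}u$, as in \cite{Pi}, which turns the Hamiltonian into $(i\nabla+\nabla\Phi)^2+c_N$. This is the Stratonovich solution. By the usual $H^2$ energy estimate, $U_N$ and $U_N^*$ depend continuously on $\Phi\in C([0,T];C^4)$, in the strong topology and uniformly on $[0,T]$.

We call $V$ \emph{renormalizable} if there are constants $c_N$ and a random strongly continuous family of unitary operators $U(t)$ such that
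\[
\E\sup_{t\le T}\|U_N(t)\psi-U(t)\psi\|_{L^2}\to0\qquad\hbox{for all $\psi\in L^2$ and $T>0$.}
\]
We call $V$ \emph{trivial} if, for every choice of $c_N$,
\[
\E\int_0^T\|U_N(t)\psi\|_{H^{-s}}^2dt\to0\qquad\hbox{for all $\psi\in L^2$ and $s,T>0$.}
\]
As $U_N$ conserves the $L^2$ norm, triviality means that the whole mass leaves every bounded set of frequencies immediately.

\subsubsection*{Earlier work \#1: static potentials}

For a time-independent white noise in $d=2,3$, the operators $-\Delta+V_N+c_N$ converge in the resolvent sense for a suitable $c_N\to\infty$. The limit is the Anderson Hamiltonian \cite{AC,La,GUZ,MvZ}, and the propagator comes from the spectral theorem. Nonlinear equations with this potential are treated in \cite{DW,GUZ} and, on $\R^d$ with $d\le3$, in \cite{MZ}. These works rely on a conserved energy and on a fixed form domain $e^XH^1$, where $X$ is a rough function built from the noise. Both are lost once the noise evolves, however slowly.

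\subsubsection*{Earlier work \#2: time-dependent potentials}

Noise that is white in time and regular in space is handled by It\^o calculus \cite{dBD}. Spatially smooth fractional noise was treated by Pinaud \cite{Pi}. A pathwise theory based on Young integration and random tensor estimates has been developed recently; see \cite{CGLLO}, which concerns modulated dispersion, and the references there.

Space-time white noise has been studied numerically \cite{DDM}. For the linear equation on the line with a mollified space-time white noise, Gu \cite{Gu} proved that the \emph{average} of the solution converges after a renormalization. He stated as an open problem the asymptotics of the solution itself, and the meaning of the limiting equation. We know of no earlier construction of \eqref{eq:main} with a time-dependent potential that needs renormalization, and of no sharp threshold for solvability.

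\subsection*{Existence of the propagator}

The deciding quantity is
\begin{equation}\label{eq:Gamma}
\Gamma_p=\int\frac{\gamma}{(\gamma+\jp{p}^2)^2}\,\nu_p(d\gamma).
\end{equation}
For $p\ne0$, it is comparable to the golden rule rate of scattering from frequency $0$ to frequency $p$. For a weak potential, Gu and Ryzhik \cite{GR} showed that the total rate is the damping rate of the low frequencies. Our potentials are not weak, so we also need to control the size of their slowly relaxing part,
\[
\sigma_p^2=\nu_p([0,\jp{p}^2]).
\]

\begin{theorem}\label{thm:exist}
Assume that one of the following holds for some $\delta\in(0,1)$:
\begin{itemize}
\item[(A)] $d\in\{2,3\}$, $\sup_p\sigma_p<\infty$, and $\Gamma_p\le C\jp{p}^{-d-\delta}$;
\item[(B)] $d\ge1$ and $\sum_p\jp{p}^\delta\big(\Gamma_p+\jp{p}^{-2}\sigma_p^2\big)<\infty$.
\end{itemize}
Then $V$ is renormalizable, with $c_N$ given by \eqref{eq:cN} in case (A) and $c_N=0$ in case (B). The limit does not depend on $\chi$.
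\end{theorem}

The main case is (A). It allows $V(t,\cdot)$ to be a spatial white noise, and then $c_N$ can be of order $\log N$ in $d=2$ and of order $N$ in $d=3$. In the proof, the resolvent of the instantaneous Hamiltonian takes the place of the conserved energy. We show that it is almost conserved \emph{in operator norm}, uniformly in $N$. This uses only the reversibility of the noise and the unitarity of $U_N$, and needs no common domain.

\subsection*{Escape of the mass}

In the other direction, we show that a divergent scattering rate forces triviality. We count only the scattering that takes place within a time $\tau_N$, chosen so short that the potential acts essentially as a phase.

\begin{theorem}\label{thm:loss}
Let $d\ge1$. Suppose that there are $\tau_N\in(0,1]$ for which
\[
m_N=\sum_p\chi_N(p)^2\big(\tau_N|p|^2+\tau_N^2|p|^4\big)\int\frac{\tau_N^2}{1+\gamma\tau_N}\nu_p(d\gamma)
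\]
stays bounded, while
\[
S_N=\sum_p\min\Big\{1,\ \chi_N(p)^2\int\frac{\gamma\,\nu_p(d\gamma)}{(\gamma+|p|^2+\tau_N^{-1})^2}\Big\}\to\infty.
\]
Then $V$ is trivial.
\end{theorem}

\subsection*{The sharp thresholds}

The two criteria are not complementary for arbitrary $\nu_p$. For example, we do not treat a series $\sum\Gamma_p$ that converges only because of logarithmic factors. They are complementary for the following two standard families.

The \emph{dynamical white noise} with exponent $z$ has $\nu_p$ equal to the unit mass at $\jp{p}^z$. It is the stationary solution of
\[
\partial_tV=-(1-\Delta)^{z/2}V+\sqrt2(1-\Delta)^{z/4}\dot W,
\]
where $\dot W$ is a space-time white noise. At each time it is a spatial white noise. The periodic \emph{fractional noise} with Hurst indices $H_0\in(1/2,1)$ and $H_1,\dots,H_d\in(0,1)$ has
\[
\nu_p(d\gamma)=r_p\gamma^{1-2H_0}d\gamma,\qquad r_p=\prod_{i=1}^d\jp{p_i}^{1-2H_i}.
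\]
Its temporal covariance is a multiple of $|t-s|^{2H_0-2}$.

\begin{theorem}\label{thm:sharp}
(i) Let $d\ge2$ and $z\ge0$, with $(d,z)\ne(4,0)$. The dynamical white noise is renormalizable if $|z-2|>d-2$, and trivial otherwise.

(ii) Let $d\ge1$. The fractional noise is renormalizable if $2H_0+H_1+\dots+H_d>d+1$, and trivial otherwise.
\end{theorem}

In two dimensions, every exponent is thus allowed except the diffusive one, $z=2$. In three dimensions, the forbidden range is $1\le z\le3$. For a noise on the circle that is white in space, the condition is $H_0>3/4$.

\subsection*{The space-time white noise on the line}

We now turn to the setting of \cite{Gu}, and allow a nonlinearity. Let $\varrho(t,x)$ be a real Schwartz function on $\R^2$, with bounded support in $t$ and with integral one. Put $V_\eps=\varrho_\eps*\dot W$, where $\varrho_\eps(t,x)=\eps^{-3}\varrho(t/\eps^2,x/\eps)$. For $\mu\in\R$, let $u_\eps$ solve
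\begin{equation}\label{eq:nls}
i\partial_tu_\eps=-\partial_x^2u_\eps+V_\eps u_\eps+\mu|u_\eps|^2u_\eps,\qquad u_\eps(0)=u_0\in\mathcal S(\R).
\end{equation}

\begin{theorem}\label{thm:white}
Fix $t>0$, and let $\eps K_\eps\to0$. Then
\[
\int_{|k|\le K_\eps}|\hat u_\eps(t,k)|^2dk\to0\quad\hbox{in probability as $\eps\to0$.}
\]
In particular, $u_\eps(t)\to0$ in probability in $H^{-s}(\R)$ for every $s>0$.
\end{theorem}

A real counterterm that depends only on time changes only the phase of $u_\eps$. Hence no such counterterm makes \eqref{eq:nls} converge to a solution of the formal white noise equation. We do not study whether an amplified version of $u_\eps$ has a limit in law.

Section~\ref{sec:est} contains a reduction to finitely many relaxation rates, together with the martingale and resolvent estimates. We use them in Section~\ref{sec:conv} to prove Theorem~\ref{thm:exist}. Section~\ref{sec:loss} is devoted to Theorems~\ref{thm:loss} and~\ref{thm:sharp}, and Section~\ref{sec:white} to Theorem~\ref{thm:white}. The Gaussian computations for the potential at a fixed time are in the Appendix.

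\section{The forward-backward decomposition and the resolvent estimates}\label{sec:est}

We write $\|\cdot\|$ for the $L^2$ norm and the operator norm, and $\|\cdot\|_q$ for the norm of the Schatten class $\mathfrak S_q$. Inner products are linear in the second argument.

\subsubsection*{Finitely many relaxation rates}

We realize $V_p$ as a sum $W_p+F_p$ of independent \emph{slow} and \emph{fast} parts, which correspond to $\gamma\le\jp{p}^2$ and $\gamma>\jp{p}^2$. Accordingly $V_N=W_N+F_N$. The variance of $W_p(t)$ is $\sigma_p^2$. Set
\begin{equation}\label{eq:bf}
b_p=\int_{\gamma\le\jp{p}^2}\gamma\,\nu_p(d\gamma),\qquad f_p=\int_{\gamma>\jp{p}^2}\frac{\nu_p(d\gamma)}{\gamma},\qquad\hbox{so that}\quad\frac{b_p}{\jp{p}^4}+f_p\le4\Gamma_p.
\end{equation}
If each $\nu_p$ has finite support, say $\nu_p=\sum_{j:p_j=p}a_j^2\delta_{\gamma_j}$, then $V_N$ is a finite sum
\begin{equation}\label{eq:finite}
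V_N(t)=\sum_j\chi_N(p_j)a_j\xi_j(t)h_{p_j}.
\end{equation}
Here the $\xi_j$ are independent stationary Ornstein--Uhlenbeck processes with variance one and rates $\gamma_j$.

Our two main inequalities, \eqref{eq:cauchy} and \eqref{eq:lossbound}, concern fixed cutoffs, and it is enough to prove them for \eqref{eq:finite}. To see this, round the slow rates down and the fast rates up to multiples of $1/n$, and discard the fast rates above $n$. This keeps $\sigma_p$ and does not increase $b_p$ or $f_p$. As $n\to\infty$, the numbers $m_N$ and $S_N$ converge to their original values. The processes $W_p$ and $\int_0^tF_p$ converge in law in $C[0,T]$, since their covariances converge and Kolmogorov's criterion holds uniformly in $n$. The propagators are continuous functions of these paths, so the inequalities pass to the limit.

\subsubsection*{The two martingales}

Fix $T>0$. By reversibility, we have on $[0,T]$
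\begin{equation}\label{eq:OU}
d\xi_j=-\gamma_j\xi_jdt+\sqrt{2\gamma_j}\,d\beta_j^+=\gamma_j\xi_jdt-\sqrt{2\gamma_j}\,d\beta_j^-.
\end{equation}
The $\beta_j^+$ are independent Brownian motions in the filtration of $\xi$. The processes $r\mapsto\beta_j^-(T)-\beta_j^-(T-r)$ are independent Brownian motions in the filtration of $r\mapsto\xi(T-r)$. Indices with $\gamma_j=0$ contribute nothing to the stochastic integrals below.

For $2\le q<\infty$ and a finite family of operators $\eta=(\eta_j)$, define the norm
\[
\tn{\eta}=\Big\|\sum_j\eta_j^*\eta_j\Big\|_{q/2}^{1/2}+\Big\|\sum_j\eta_j\eta_j^*\Big\|_{q/2}^{1/2}\le2\Big(\sum_j\|\eta_j\|_q^2\Big)^{1/2}.
\]
It does not increase if all the $\eta_j$ are multiplied, on either side, by one contraction. For independent Brownian motions $\beta_j$ and continuous adapted $\mathfrak S_q$-valued integrands, we have
\begin{equation}\label{eq:BDG}
\E\sup_{t\le T}\Big\|\sum_j\int_0^t\eta_jd\beta_j\Big\|_q^2\le C_q\,\E\int_0^T\tn{\eta(s)}^2ds.
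\end{equation}
This is the maximal inequality in a space of martingale type $2$ \cite{NVW}, which $\mathfrak S_q$ is by \cite{TJ}, combined with the noncommutative Khintchine inequality \cite{LP}.

The next lemma rests on the decomposition of Lyons and Zheng \cite{LZ}. That decomposition was used for Banach-valued functions in \cite{NPSS} and for singular SPDEs in \cite{GJ}. The additional point here is that the integrand may contain propagators, although they depend on the whole past.

\begin{lemma}\label{lem:LZ}
Let each of $U,\tilde U$ be either the identity or the propagator of an operator $-\Delta+v(\xi(t),x)$, with $v$ real and smooth. Let $\eta_j$ be smooth $\mathfrak S_q$-valued functions of $\xi$, and put $k_j(s)=U(s)^*\eta_j(\xi(s))\tilde U(s)$. Then
\begin{equation}\label{eq:LZ1}
\E\sup_{t\le T}\Big\|\sum_j\int_0^tk_j\circ d\xi_j\Big\|^2\le C_qT\,\E\tn{(\gamma_j^{1/2}\eta_j)}^2.
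\end{equation}
If $\gamma_j>0$ and $\partial\eta_j/\partial\xi_j=0$ for each $j$ in the sum, then also
\begin{equation}\label{eq:LZ2}
\E\sup_{t\le T}\Big\|\sum_j\int_0^tk_j\xi_j\,ds\Big\|^2\le C_qT\,\E\tn{(\gamma_j^{-1/2}\eta_j)}^2.
\end{equation}
\end{lemma}

{\bf Proof.} The matrix elements of $k_j$ between smooth functions are continuous semimartingales, and this defines the Stratonovich integral. Let $I_j^+(t)$ be the limit of the Riemann sums for $\int_0^tk_jd\beta_j^+$ with left endpoints. Let $I_j^-(t)$ be the limit of those for $\int_0^tk_jd\beta_j^-$ with right endpoints. We use the first form of \eqref{eq:OU} in the left sums for $\int k_jd\xi_j$, and the second form in the right sums. Their average and their difference give
\[
\int_0^tk_j\circ d\xi_j=\sqrt{\gamma_j/2}\,(I_j^+-I_j^-),\qquad [k_j,\xi_j]_t=2\gamma_j\int_0^tk_j\xi_jds-\sqrt{2\gamma_j}\,(I_j^++I_j^-).
\]
The covariation vanishes if $\partial\eta_j/\partial\xi_j=0$, because the propagators are $C^1$ in time on smooth functions.

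The terms with $I_j^+$ are It\^o integrals, to which we apply \eqref{eq:BDG} and stationarity. For the other terms, write
\[
k_j(s)=U(T)^*\big[U(T,s)\eta_j(\xi(s))\tilde U(T,s)^*\big]\tilde U(T).
\]
The bracket is continuous in $\mathfrak S_q$ and depends only on $\xi|_{[s,T]}$. Therefore
\[
I_j^-(t)=U(T)^*\big(M_j(T)-M_j(T-t)\big)\tilde U(T),
\]
where $M_j$ is the It\^o integral of the bracket in reversed time. The outer unitary factors are the same for all $j$ and do not change the norms, so \eqref{eq:BDG} applies again.~$\Box$

\subsubsection*{Operators with a prescribed ground state}

For a real continuous function $X$, let $\cL_X\ge0$ be the operator with the quadratic form $\int e^{2X}|\nabla(e^{-X}f)|^2$ on $e^XH^1$. If $Z$ is real and continuous, then
\begin{equation}\label{eq:res}
(\cL_X+Z+i\lambda)^{-1}=e^X\big[-\nabla\cdot e^{2X}\nabla+e^{2X}(Z+i\lambda)\big]^{-1}e^X.
\end{equation}
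The bracket is an isomorphism from $H^1$ to $H^{-1}$. Hence this resolvent is a norm continuous function of $(X,Z)\in C^0\times C^0$. For smooth $X$, we have
\[
\cL_X=A^*A=-\Delta+\Delta X+|\nabla X|^2,\qquad A=\nabla-\nabla X.
\]
Throughout, $\lambda\ge1$, $q>d+1$ and $G=(\cL_X+\lambda)^{-1}$. By the min-max principle, the eigenvalues of $\cL_X$ are at least $e^{-4\|X\|_{L^\infty}}$ times those of $-\Delta$. Also, $\|AG^{1/2}\|\le1$ and $[\cL_X,h_p]=A^*(\nabla h_p)-(\nabla h_p)\cdot A$. It follows that
\begin{equation}\label{eq:G}
\|\lambda G\|_q\le C_qe^{4\|X\|_{L^\infty}}\lambda^{d/(2q)},\qquad\|G[\cL_X,h_p]G\|_q\le C|p|\lambda^{-1/2}\|G\|_q.
\end{equation}
The first bound also holds with $q/2$ in place of $q$.

\begin{lemma}\label{lem:det}
Let $d\in\{2,3\}$ and $0<\theta<s<2-d/2$. If $X$ is smooth and $\|X\|_{C^s}\le K$, then, with $C=C(K,s,\theta)$,
\[
\|G\|_{L^2\to L^\infty}\le C\lambda^{-s/2},\qquad\sum_p\jp{p}^{2\theta}(\lambda Gh_pG)^2\le C\lambda^{-(s-\theta)/2}\,\lambda G.
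\]
\end{lemma}

{\bf Proof.} The function $\phi=e^{-X}f$ solves $-\nabla\cdot(e^{2X}\nabla\phi)=e^X\cL_Xf$. For $r=d/(1-s)$, we have $L^2\subset W^{-1,r}$ and $W^{1,r}\subset C^s$. The $W^{1,r}$ estimate for divergence form equations with uniformly continuous coefficients \cite{GM} thus gives
\[
\|f\|_{C^s}\le C(\|\cL_Xf\|+\|f\|).
\]
For $0\le\alpha\le s$, mollification at the scale $\lambda^{-1/2}$ gives
\[
\|f\|_{C^\alpha}\le C\lambda^{-(s-\alpha)/2}\|f\|_{C^s}+C\lambda^{\alpha/2+d/4}\|f\|.
\]
Together these yield
\begin{equation}\label{eq:holder}
\|G\|_{L^2\to C^\alpha}\le C\lambda^{-(s-\alpha)/2},
\end{equation}
which contains the first claim.

Let $g_l=Gh_l$. We use \eqref{eq:holder} with $\alpha=0$ and with $\alpha=(s+\theta)/2$ to get
\[
\sum_l|g_l(x)|^2\le C\lambda^{-s},\qquad\sum_l|g_l(x)-g_l(y)|^2\le C\lambda^{-(s-\theta)/2}|x-y|^{s+\theta}.
\]
The $H^\theta$ seminorm of a function $F$ is equivalent to $(\iint|F(x)-F(y)|^2|x-y|^{-d-2\theta})^{1/2}$. By Parseval's identity, applied twice,
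\[
\sum_p\jp{p}^{2\theta}\|Gh_pf\|^2=\sum_l\|fg_l\|_{H^\theta}^2\le C\lambda^{-s}\|f\|_{H^\theta}^2+C\lambda^{-(s-\theta)/2}\|f\|^2.
\]
Since $s>\theta$, multiplication by $e^X$ is bounded on $H^\theta$. Hence
\[
\|f\|_{H^\theta}^2\le C\lambda^{\theta-1}(\|\nabla\phi\|^2+\lambda\|\phi\|^2)\le C\lambda^{\theta-1}\jp{f,(\cL_X+\lambda)f}.
\]
The choice $f=\lambda Gg$, with $g\in L^2$ arbitrary, proves the second claim.~$\Box$

\subsubsection*{The instantaneous resolvent}

We now freeze the time. The following static result is proved in the Appendix.

\begin{lemma}\label{lem:frozen}
Let $d\in\{2,3\}$ and $\sup_p\sigma_p<\infty$. There are constants $c_N$ and smooth real functions $X_N,Z_N$, depending continuously on $W_N$, such that
\[
-\Delta+W_N+c_N=\cL_{X_N}+Z_N.
\]
The pair $(X_N,Z_N)$ converges in probability in $C^s\times C^0$ for all $s<2-d/2$, and its limit does not depend on $\chi$.
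\end{lemma}

In case (A), set $L_N=-\Delta+W_N+c_N$. In case (B), set instead
\begin{equation}\label{eq:LB}
X_N=-(1-\Delta)^{-1}W_N,\qquad L_N=\cL_{X_N}=-\Delta+W_N+X_N+|\nabla X_N|^2.
\end{equation}
In the latter case, the Gaussian fields $X_N$ converge in $L^2(\Omega;C^1)$ by Kolmogorov's criterion, so their $C^1$ norms have uniformly Gaussian tails. In both cases we define
\[
Q_N=i\lambda(L_N+i\lambda)^{-1},
\]
which is a normal contraction. We write $\partial_p$ for the derivative with respect to the coefficient $W_p$.

\begin{proposition}\label{prop:Q}
Assume (A) or (B). There is a random self-adjoint operator $L$, not depending on $\chi$, such that $\E\|Q_N-i\lambda(L+i\lambda)^{-1}\|\to0$ for each $\lambda$. Moreover, there are $q<\infty$ and $\delta_1>0$ such that, uniformly in $N$ and $\lambda\ge1$, we have $\E\|Q_N\|_q^2\le C\lambda$ and
\begin{equation}\label{eq:Q}
\E\tn{(b_p^{1/2}\partial_pQ_N)}^2+\sum_pf_p\,\E\|[h_p,Q_N]\|_q^2\le C\lambda^{-2\delta_1}.
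\end{equation}
\end{proposition}

{\bf Proof.} The convergence follows from \eqref{eq:res}. In this proof, $\lesssim$ allows a random factor that does not depend on $p$ and has all moments bounded uniformly in $N$ and $\lambda$.

\emph{Step 1: comparison with $\cL_X$.} We claim that $L_N=\cL_X+Z$, with smooth $X,Z$ such that
\[
e^{\|X\|_{L^\infty}}\lesssim1,\qquad\|J_\pm\|\lesssim1,\qquad\hbox{where }J_\pm=(\cL_X+\lambda)(L_N\pm i\lambda)^{-1}.
\]
In case (B), take $X=X_N$ and $Z=0$.

In case (A), Lemma~\ref{lem:frozen} gives only tightness. We obtain moments from Gaussian isoperimetry, in the manner of \cite{FO}. Let $2\theta=4-d-\delta$, and fix $s\in(\theta,2-d/2)$. Write $W_p=\sigma_py_p$, where $y$ is a standard Gaussian vector indexed by the support of $\chi_N$. Choose $K$ so large that the closed set
\[
\mathcal A_N=\{y:\|X_N\|_{C^s}+\|Z_N\|_{L^\infty}\le K\}
\]
has probability at least $1/2$ for all $N$. By \cite{Bo}, the Euclidean distance $\rho$ from $y$ to $\mathcal A_N$ satisfies $\mathbb P(\rho>r)\le e^{-r^2/2}$. If $y'$ is a nearest point of $\mathcal A_N$, then $L_N(y)=\cL_X+Z$ with
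\[
X=X_N(y'),\qquad Z=Z_N(y')+W_N(y-y'),\qquad\|Z\|_{L^2}\le K+C\rho.
\]
Apply the first bound of Lemma~\ref{lem:det} with $\lambda$ replaced by $\Lambda=C'(1+\rho)^{2/s}$. For $C'$ large, it gives $\|Zf\|\le\frac12\|\cL_Xf\|+\Lambda\|f\|$. Thus $\|\cL_Xf\|\le2\|L_Nf\|+2\Lambda\|f\|$, and $\|J_\pm\|\le3+2\Lambda$. This proves the claim.

Since $(L_N+i\lambda)^{-1}=GJ_+=J_-^*G$, we obtain $\|Q_N\|_q\lesssim\lambda^{d/(2q)}$ and
\begin{equation}\label{eq:transfer}
[h_p,Q_N]=i\lambda J_-^*G[\cL_X,h_p]GJ_+,\qquad\partial_pQ_N=-i\lambda J_-^*G(\partial_pL_N)GJ_+.
\end{equation}

\emph{Step 2: the commutators.} By \eqref{eq:G} and \eqref{eq:transfer},
\[
\|[h_p,Q_N]\|_q\lesssim\lambda^{d/(2q)}\min(1,|p|\lambda^{-1/2}).
\]
In both cases $\sum_pf_p\jp{p}^{\delta/2}<\infty$. Hence the second term in \eqref{eq:Q} is at most $C\lambda^{d/q-\delta/4}$.

\emph{Step 3: the derivatives in case (A).} Here $\partial_pL_N=\chi_N(p)h_p$, and $b_p\le C\jp{p}^{2\theta}$ by \eqref{eq:bf}. The operators $Gh_pG$ are self-adjoint. Lemma~\ref{lem:det} and \eqref{eq:transfer} therefore give
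\[
\tn{(b_p^{1/2}\partial_pQ_N)}^2\lesssim\lambda^{-(s-\theta)/2}\|\lambda G\|_{q/2}\lesssim\lambda^{d/q-(s-\theta)/2}.
\]

\emph{Step 4: the derivatives in case (B).} Let $g=\partial_pX=-\chi_N(p)\jp{p}^{-2}h_p$. Then $\partial_pA=gA-Ag$, so
\[
\partial_pL_N=\Delta g+2\nabla X\cdot\nabla g=2A^*gA-g\cL_X-\cL_Xg.
\]
The first expression is a function bounded by $C(1+\|\nabla X\|_{L^\infty})$. The second one, with $\|AG\|_{2q}^2\le\|G\|_q$, gives $\|G(\partial_pL_N)G\|_q\le4\|g\|_{L^\infty}\|G\|_q$. Thus
\[
\|\partial_pQ_N\|_q\lesssim\lambda^{d/(2q)}\min(\lambda^{-1},\jp{p}^{-2}).
\]
As $\sum_pb_p\jp{p}^{\delta-4}<\infty$, the first term in \eqref{eq:Q} is at most $C\lambda^{d/q-\delta/2}$.

All the exponents in Steps 2--4 are negative when $q$ is large.~$\Box$

\section{Convergence of the propagators}\label{sec:conv}

Here we prove Theorem~\ref{thm:exist}. Let $\U_N$ be the propagator of $L_N(t)+F_N(t)$. In case (A), it is equal to $U_N$. Fix $T$, $\lambda$, two cutoffs $N,M$, and a unit vector $\psi$.

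\subsubsection*{An approximate intertwining}

Set $B(t)=Q_N(t)Q_M(t)$. As in the proof of the Trotter--Kato theorem, the identity $L_NQ_N=i\lambda(1-Q_N)$ gives
\[
i(L_NB-BL_M)=\lambda(Q_N-Q_M).
\]
For a potential of the form \eqref{eq:finite}, the chain rule then reads
\[
d(\U_N^*B\,\U_M)=\U_N^*\big[\lambda(Q_N-Q_M)+i(F_NB-BF_M)\big]\U_Mdt+\sum_{j\ \mathrm{slow}}a_j\,\U_N^*(\partial_{p_j}B)\,\U_M\circ d\xi_j.
\]
We estimate the last sum by \eqref{eq:LZ1}. For the fast part, we have
\[
F_NB-BF_M=\sum_{j\ \mathrm{fast}}a_j\xi_j\big(\chi_N(p_j)[h_{p_j},B]+(\chi_N-\chi_M)(p_j)Bh_{p_j}\big).
\]
Since $B$ depends only on the slow variables, \eqref{eq:LZ2} applies to this sum. We also use \eqref{eq:LZ1} with $U=\tilde U=1$ to bound $B(t)-B(0)$. Define
\[
\mathcal R=\sup_{t\le T}\|\U_N(t)^*B(t)\U_M(t)-B(0)\|+\sup_{t\le T}\|B(t)-B(0)\|+\|(1-Q_N(0))\psi\|+\|(1-Q_M(0))\psi\|.
\]
The Leibniz rule and Proposition~\ref{prop:Q} show that $\E\mathcal R\le r_{N,M}(\lambda)$, where
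\begin{align*}
r_{N,M}(\lambda)={}&C\lambda^{-\delta_1}+C\lambda\,\E\|Q_N-Q_M\|+C\lambda\Big(\sum_pf_p|\chi_N(p)-\chi_M(p)|^2\Big)^{1/2}\\
&+\E\|(1-Q_N)\psi\|+\E\|(1-Q_M)\psi\|.
\end{align*}
As $L$ is self-adjoint, $i\lambda(L+i\lambda)^{-1}\to1$ strongly when $\lambda\to\infty$. Therefore
\begin{equation}\label{eq:r}
\lim_{\lambda\to\infty}\limsup_{N,M\to\infty}r_{N,M}(\lambda)=0.
\end{equation}

\subsubsection*{Removing the resolvents}

The last two terms of $\mathcal R$ bound both $\|B(0)\psi-\psi\|$ and $\|B(0)^*\psi-\psi\|$. Hence, for $t\le T$,
\begin{equation}\label{eq:inter}
\|B(t)\U_M(t)\psi-\U_N(t)\psi\|\le\mathcal R,\qquad\|B(0)^*\U_N(t)^*\psi-\U_M(t)^*\psi\|\le\mathcal R.
\end{equation}
By the spectral theorem, $\|Q_Nf\|^2+\|f-Q_Nf\|^2=\|f\|^2$. Using this for both factors of $B$, we get
\[
\|f-Bf\|^2\le2(\|f\|^2-\|Bf\|^2),
\]
and the same holds for $B^*$. For $f=\U_M(t)\psi$, the first bound in \eqref{eq:inter} implies $\|B(t)f\|\ge1-\mathcal R$. Thus $\|f-B(t)f\|\le2\sqrt{\mathcal R}$, and
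\[
\|\U_N(t)\psi-\U_M(t)\psi\|\le\mathcal R+2\sqrt{\mathcal R}.
\]
The second bound in \eqref{eq:inter} is treated in the same way. Taking expectations, we arrive at
\begin{equation}\label{eq:cauchy}
\E\sup_{t\le T}\Big(\|(\U_N-\U_M)\psi\|+\|(\U_N^*-\U_M^*)\psi\|\Big)\le2r_{N,M}(\lambda)+4\sqrt{r_{N,M}(\lambda)}.
\end{equation}
The right side depends on the measures $\nu_p$ only through $\sigma_p$ and upper bounds on $b_p$ and $f_p$. By the reduction in Section~\ref{sec:est}, \eqref{eq:cauchy} holds for general $\nu_p$.

By \eqref{eq:r}, both $\U_N\psi$ and $\U_N^*\psi$ are Cauchy in $L^1(\Omega;C([0,T];L^2))$. Along a subsequence, they converge almost surely for all integers $T$ and all $\psi$ in a countable dense set, hence for all $\psi$. A strong limit of unitary operators whose adjoints also converge strongly is unitary. The argument allows different functions $\chi$ for $N$ and $M$, so the limit does not depend on $\chi$. This settles case (A).

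In case (B), the true Hamiltonian is $L_N+F_N+Z_N$, where $Z_N=-X_N-|\nabla X_N|^2$ by \eqref{eq:LB}. By stationarity, $Z_N$ converges in $L^1(\Omega\times[0,T];C^0)$. We have $U_N=\U_NY_N$, where
\[
iY_N'=\U_N^*Z_N\,\U_NY_N,\qquad Y_N(0)=1.
\]
Along almost surely convergent subsequences, each term of the Dyson series for $Y_N$ converges strongly and uniformly in $t$, and so does its adjoint. The $n$th term is bounded by $\|Z_N\|_{L^1_tL^\infty_x}^n/n!$. Hence $Y_N$ and $Y_N^*$ converge, and Theorem~\ref{thm:exist} follows.~$\Box$

\section{The loss of mass}\label{sec:loss}

We prove Theorem~\ref{thm:loss} and then deduce Theorem~\ref{thm:sharp}. We may take $c_N=0$. Fix $k\in\Z^d$ and a unit vector $\psi$, and write $U=U_N$ and $u(t)=U(t)\psi$. We will show that, for $0<\kappa<\min(1,T)$,
\begin{equation}\label{eq:lossbound}
\E\int_0^T|\jp{e_k,u(s)}|^2ds\le C_{k,T}\Big((1+m_N)\kappa+\frac1{\kappa\sqrt{S_N}}\Big).
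\end{equation}
Letting $N\to\infty$ and then $\kappa\to0$ gives the theorem, since the modes $|k|>K$ contribute at most $K^{-2s}$ to $\|u\|_{H^{-s}}^2$.

The idea is that the mass present at frequency $k$ correlates the final state with every mode of the noise. The sum of these correlations is limited by the It\^o isometry.

We work with \eqref{eq:finite} and absorb $\chi_N(p_j)$ into $a_j$. Set
\[
t_j=\frac{\kappa}{\gamma_j+|p_j|^2+\tau_N^{-1}},\qquad\ell_j=\int_0^{t_j}e^{-\gamma_jr}dr\ge\frac{t_j}2,\qquad\alpha_j=a_j\sqrt{2\gamma_j}.
\]

\subsubsection*{The short time estimate}

Let $|r-s|\le\tau_N$ and $\Phi=\int_s^rV_N$. The bound $\int_0^t\int_0^te^{-\gamma|a-b|}dadb\le3t^2/(1+\gamma t)$ gives
\[
\E|\nabla\Phi|^2\le3m_N\tau_N^{-1},\qquad\E|\Delta\Phi|^2\le3m_N\tau_N^{-2}.
\]
The function $e^{-i\Phi}e_l$ solves the equation without the Laplacian, and $|\Delta(e^{-i\Phi}e_l)|\le|l-\nabla\Phi|^2+|\Delta\Phi|$. By Duhamel's formula and the equivalence of Gaussian moments,
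\[
\E\|U(r,s)e_l-e^{-i\Phi}e_l\|\le C|r-s|\big(|l|^2+(1+m_N)\tau_N^{-1}\big).
\]
We use this with $l=k$ and $l=k+p$, where $p=\pm p_j$. For $|r-s|\le t_j$, we obtain
\begin{equation}\label{eq:short}
\E\|U(s,r)e_{-p}U(r,s)e_pe_k-e_k\|=\E\|U(r,s)e_{k+p}-e_pU(r,s)e_k\|\le C_k(1+m_N)\kappa.
\end{equation}

\subsubsection*{Integration by parts}

Let $\Pi$ be the orthogonal projection onto $u(T)$. From \eqref{eq:OU},
\[
\xi_j(r)=e^{-\gamma_j(T-r)}\xi_j(T)+\sqrt{2\gamma_j}\int_r^Te^{-\gamma_j(s-r)}d\beta_j^-(s),
\]
and $\xi(T)$ is independent of $\beta^-$. The operator $\Pi$ is a smooth Lipschitz function of the path $\xi$. By Duhamel's formula, its Malliavin derivative with respect to $\beta_j^-$ is
\begin{equation}\label{eq:mall}
D^j_s\Pi=-i\alpha_j\int_0^se^{-\gamma_j(s-r)}\big[U(T,r)h_{p_j}U(r,T),\Pi\big]dr.
\end{equation}
We test it against
\[
\eta_j(s)=\eta_j^0(s)-e^{-\gamma_jt_j}\eta_j^0(s+t_j),\qquad\eta_j^0(s)=1_{[\kappa,T]}(s)\,U(T,s)\,|h_{p_j}e_k\rangle\langle e_k|\,U(s,T).
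\]
The operator $\eta_j(s)$ depends only on $\xi|_{[s,T]}$, and its Hilbert--Schmidt norm is at most $2$. Let $w_j$ be real weights. Gaussian integration by parts and the It\^o isometry in reversed time give
\begin{equation}\label{eq:ibp}
\Big|\sum_jw_j\E\int_0^T\Tr(D^j_s\Pi\,\eta_j(s))ds\Big|=\Big|\E\Tr\Big(\Pi\sum_jw_j\int_0^T\eta_jd\beta_j^-\Big)\Big|\le2\Big(T\sum_jw_j^2\Big)^{1/2}.
\end{equation}

The second term in $\eta_j$ removes the memory in \eqref{eq:mall}. Indeed, $t_j\le\kappa$, so a shift of $s$ gives
\begin{align}
\int_0^T\Tr(D^j_s\Pi\,\eta_j(s))ds&=\int_\kappa^T\Tr\big((D^j_s\Pi-e^{-\gamma_jt_j}D^j_{s-t_j}\Pi)\eta_j^0(s)\big)ds\nonumber\\
&=-i\alpha_j\int_\kappa^T\int_{s-t_j}^se^{-\gamma_j(s-r)}\big(\mathcal G_{p_j}-\mathcal D_{p_j}\big)drds.\label{eq:gainloss}
\end{align}
Here the gain and the loss terms are
\begin{align*}
\mathcal G_p&=\jp{e_k,U(s,r)h_pU(r,s)u(s)}\,\jp{u(s),h_pe_k},\\
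\mathcal D_p&=\jp{e_k,u(s)}\,\jp{u(s),U(s,r)h_pU(r,s)h_pe_k}.
\end{align*}

Choose $\theta_p=\theta_{-p}\in(0,1]$ so that
\[
\omega_p:=\theta_p\sum_{j:p_j=p}\alpha_j^2\ell_j^2=\min\Big\{1,\sum_{j:p_j=p}\alpha_j^2\ell_j^2\Big\},
\]
and let $w_j=\theta_{p_j}\alpha_j\ell_j$ and $\omega=\sum_p\omega_p$. Then
\[
\sum_jw_j^2\le\omega,\qquad\omega\ge\kappa^2S_N/2.
\]
Multiply \eqref{eq:gainloss} by $w_j$ and sum over $j$. For each $s$, the terms with $p_j=p$ carry the total weight $\omega_p$. The functions $h_pe_k$ are orthonormal, so the gain terms contribute at most
\[
\sqrt2\sum_p\omega_p|\jp{u(s),h_pe_k}|\le\Big(2\sum_p\omega_p^2\Big)^{1/2}\le\sqrt{2\omega}.
\]
In the loss terms we combine $p$ with $-p$. For any operator $O$,
\[
h_pOh_p+h_{-p}Oh_{-p}=e_{-p}Oe_p+e_pOe_{-p}.
\]
Thus \eqref{eq:short} implies
\[
\E\big|\tfrac12(\mathcal D_p+\mathcal D_{-p})-|\jp{e_k,u(s)}|^2\big|\le C_k(1+m_N)\kappa.
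\]
Inserting these bounds into \eqref{eq:ibp}, we find
\[
\omega\,\E\int_\kappa^T|\jp{e_k,u(s)}|^2ds\le2\sqrt{T\omega}+T\sqrt{2\omega}+C_k(1+m_N)\kappa T\omega.
\]
The interval $[0,\kappa]$ contributes at most $\kappa$ to the integral. This proves \eqref{eq:lossbound} and Theorem~\ref{thm:loss}.~$\Box$

\subsubsection*{The dynamical white noise}

Let $\bar z=\max(z,2)$. Then $\Gamma_p\asymp\jp{p}^{z-2\bar z}=\jp{p}^{-2-|z-2|}$. If $|z-2|>d-2$, there are two possibilities. Either $z<4-d$, and (A) holds. Or $z>d$, in which case $\sigma_p=0$ for $p\ne0$ and (B) holds.

Now let $|z-2|\le d-2$, and take $\tau_N=N^{-\theta}$ with $\theta=\max\{(d+2)/3,(d+4)/4\}$. Then
\[
m_N\le CN^{d-2\theta}(N^{2-\theta}+N^{4-2\theta})\le C.
\]
Fix $c>0$ with $\chi\ge1/2$ on the ball of radius $c$. If $\theta<\bar z$, each $p$ with $N^{\theta/\bar z}\le|p|\le cN$ contributes at least $c'|p|^{-d}$ to $S_N$. Hence $S_N\ge c''\log N$ for large $N$. If $\theta\ge\bar z$, then $d\ge4$ and $\theta=(d+2)/3$. The modes with $cN/2\le|p|\le cN$ give
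\[
S_N\ge c'\min(N^d,N^{d+z-2\theta}),\qquad d+z-2\theta=z+\frac{d-4}3>0.
\]
In both cases Theorem~\ref{thm:loss} applies.

\subsubsection*{The fractional noise}

Write $H=H_0$ and $\alpha=\sum_{i=1}^d(2-2H_i)$. We have $\sum_{|p|\le K}r_p\le CK^\alpha$ for $K\ge1$. We also have $r_p\ge c'|p|^{\alpha-d}$ on the cone where $|p_i|\ge|p|/(2\sqrt d)>0$ for all $i$. The condition in Theorem~\ref{thm:sharp}(ii) reads $\alpha<4H-2$. Since
\[
\Gamma_p\asymp\jp{p}^{-2}\sigma_p^2\asymp r_p\jp{p}^{2-4H},
\]
this condition implies (B).

Now let $\alpha\ge4H-2$. By scaling, the integrals in $m_N$ and $S_N$ are constant multiples of $r_p\tau_N^{2H}$ and $r_p(|p|^2+\tau_N^{-1})^{1-2H}$. Thus $m_N$ is bounded for
\[
\tau_N=N^{-\theta},\qquad\theta=\max\Big\{\frac{\alpha+2}{2H+1},\frac{\alpha+4}{2H+2}\Big\}.
\]
If $\alpha<4H$, then $\theta<2$, and the modes in the cone with $N^{\theta/2}\le|p|\le cN$ give $S_N\ge c'\log N$. If $\alpha\ge4H$, then $\theta=(\alpha+2)/(2H+1)\ge2$, and
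\[
S_N\ge c'\min(N^d,N^{\alpha-(2H-1)\theta}),\qquad\alpha-(2H-1)\theta=\frac{2\alpha-4H+2}{2H+1}>0.
\]
Theorem~\ref{thm:sharp} is proved.~$\Box$

\section{The space-time white noise}\label{sec:white}

To prove Theorem~\ref{thm:white}, we look only at a short window before the time $t$. In this window the nonlinearity is negligible, and the noise empties the low frequencies whatever the incoming state is.

After a shift in time and a rescaling of $\eps$, we may assume that $\varrho$ is supported in $[0,1]\times\R$. Set
\[
\tau=\eps^{4/3},\qquad n=\lceil\eps^{-13/30}\rceil,\qquad s_j=t-(n-j)\tau,\quad0\le j\le n.
\]
Let $V'$ be the convolution of $\varrho_\eps$ with the restriction of $\dot W$ to the time intervals $[s_j,s_{j+1}-\eps^2]$, $0\le j<n$. The restrictions of $V'$ to the blocks $[s_j,s_{j+1}]$ are independent of each other and of $u_\eps(s_0)$. On $[s_0,t]$, we have $V'=V_\eps$ except within distance $\eps^2$ of the points $s_j$. Let $U'$ be the propagator of $-\partial_x^2+V'$, and write $u=u_\eps$. Then
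\begin{equation}\label{eq:duh}
u(t)=U'(t,s_0)u(s_0)-i\int_{s_0}^tU'(t,s)\big[(V_\eps-V')u+\mu|u|^2u\big]ds.
\end{equation}

\subsubsection*{The error terms}

The mass of $u$ is conserved. For $\mathcal H=\|\partial_xu\|^2+\frac\mu2\|u\|_{L^4}^4$, direct computation and the Gagliardo--Nirenberg inequality give
\begin{equation}\label{eq:energy}
\Big|\frac{d\mathcal H}{ds}\Big|\le2\|u\,\partial_xV_\eps\|\|\partial_xu\|,\qquad\|\partial_xu\|^2\le2\mathcal H+C,\qquad\Big|\frac d{ds}\|\jp{x}u\|\Big|\le2\|\partial_xu\|.
\end{equation}
The potential and its derivatives grow more slowly than any power of $|x|$. So \eqref{eq:energy}, applied to truncated potentials, gives a global solution with $\partial_xu,\,xu\in L^2$. It is unique by the $L^2$ estimate, since $H^1\subset L^\infty$. The same construction gives $U'$.

We use Gaussian tail bounds on cells of size $\eps^2\times\eps$ and a union bound. With probability tending to one,
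\[
|V_\eps|+|V'|+\eps|\partial_xV_\eps|\le\eps^{-3/2}(\jp{x}/\eps)^{1/100}\quad\hbox{on }[0,t]\times\R.
\]
On this event, \eqref{eq:energy} and H\"older's inequality show that $Y=\sup_{s\le t}\|\jp{x}u(s)\|$ obeys $Y\le C(1+\eps^{-3}Y^{1/100})$. Hence $Y\le C\eps^{-4}$, and
\[
\sup_{s\le t}\big(\|V_\eps u\|+\|V'u\|\big)\le\Lambda:=C\eps^{-31/20}.
\]
The term with $V_\eps-V'$ in \eqref{eq:duh} thus has norm at most $Cn\eps^2\Lambda\le C\eps^{1/60}$.

On an interval $I\subset[0,t]$ of length at most $1/\Lambda$, the Strichartz estimate for the free equation gives
\[
\|u\|_{L^6(I\times\R)}\le C\big(1+|I|^{1/2}\|u\|_{L^6(I\times\R)}^3\big).
\]
For small $\eps$, a continuity argument yields $\|u\|_{L^6(I\times\R)}\le C$. Thus $\int_I\||u|^2u\|ds\le C\Lambda^{-1/2}$. Summing over such intervals, we see that the cubic term in \eqref{eq:duh} has norm at most $Cn\tau\Lambda^{1/2}\le C\eps^{1/8}$. Therefore
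\begin{equation}\label{eq:window}
\|u(t)-U'(t,s_0)u(s_0)\|\to0\quad\hbox{in probability.}
\end{equation}

\subsubsection*{One block}

Let $P$ be the Fourier multiplier whose symbol $P(k)$ is the indicator of $|k|\le K_\eps$. Put $\eta=\tau/\eps=\eps^{1/3}$. We expand the propagator over one block in its Duhamel series,
\[
\mathsf U=U'(s_{j+1},s_j)=e^{i\tau\partial_x^2}\sum_{m\ge0}I_m,
\]
where $I_m$ has degree $m$ in $V'$. The following count of Wick pairings is the one in \cite{BKR} and \cite[Section 2]{GR}.

The field $V'$ is stationary in $x$. The spatial Fourier transform of its covariance at two times $r,r'$ has $L^1$ norm at most $C\eps^{-3}1_{|r-r'|\le\eps^2}$. Thus $\E\{I_m^*PI_{m'}\}$ is a Fourier multiplier, and it vanishes if $m+m'$ is odd. If $m+m'=2l$, we bound all phases by one and sum over the pairings. The resulting integrand is symmetric in the times, so
\[
\|\E\{I_m^*PI_{m'}\}\|\le\frac{(2l-1)!!}{m!\,m'!}(C\eta)^l.
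\]
In the same way, the remainder after the term $I_m$, applied to a unit vector, has mean square at most $C_\eps^{m+1}(2m+1)!!/(m!)^2$. This tends to zero as $m\to\infty$, which justifies the expansion.

The terms with $l\ge2$ sum to $O(\eta^2)$. For $l=1$, we use the identity $I_2+I_2^*=-I_1^*I_1$ and the fact that $\E I_2$ commutes with $P$. Uniformly in $k$, the symbol of $\E\{\mathsf U^*P\mathsf U\}$ is therefore
\[
P(k)+\int_\R J(k,k')\big(P(k')-P(k)\big)dk'+O(\eta^2),
\]
where
\[
J(k,k')=\frac{\tau-\eps^2}{2\pi}\big|\hat\varrho\big(\eps^2(k^2-k'^2),\eps(k'-k)\big)\big|^2.
\]
We have $J\le C\tau$. Since $\hat\varrho(0,0)=1$, we also have $\int J(k,k')dk'\ge c\eta$ for $|k|\le1/\eps$. For small $\eps$, this gives the operator inequality
\[
\E\{\mathsf U^*P\mathsf U\}\le(1-c\eta)P+C\eta(\eps K_\eps+\eta).
\]
Each block is independent of the state that enters it. We may thus iterate over the $n$ blocks:
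\[
\E\|PU'(t,s_0)u(s_0)\|^2\le\big(e^{-cn\eta}+C\eps K_\eps+C\eta\big)\|u_0\|^2.
\]
The right side tends to zero, because $n\eta\ge\eps^{-1/10}$. Together with \eqref{eq:window}, this proves the first claim of Theorem~\ref{thm:white}. The second follows on taking $K_\eps=\eps^{-1/2}$.~$\Box$

\appendix

\section{The Hamiltonian at a fixed time}

We prove Lemma~\ref{lem:frozen}. The exponential transform is due to Hairer and Labb\'e \cite{HL}, and its use for quadratic forms follows \cite{GUZ,MvZ}. We give the computations because we assume no regularity of $\sigma_p$. The index $N$ is dropped from all fields.

Define
\[
X_1=-(1-\Delta)^{-1}W,\qquad\Sigma=|\nabla X_1|^2-\E|\nabla X_1|^2,\qquad X_2=(1-\Delta)^{-1}\Sigma,\qquad X_0=X_1+X_2,
\]
and
\begin{equation}\label{eq:cN}
c_N=\E|\nabla X_1|^2+\E|\nabla X_2|^2.
\end{equation}
Then $-\Delta+W+c_N=\cL_{X_0}+e^{-2X_0}\Xi$, where, with $\cE=e^{2X_1}$,
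\begin{equation}\label{eq:Xi}
\Xi=-e^{2X_0}\big(X_0+|\nabla X_2|^2-\E|\nabla X_2|^2\big)-e^{2X_2}\nabla\cE\cdot\nabla X_2.
\end{equation}
We will show that $(X_0,\Xi)$ converges in probability in $C^s\times C^{-3/4}$ for all $s<2-d/2$, to a limit that does not depend on $\chi$.

This implies the lemma. Let $\bar\Xi=\int\Xi$, and let $Y$ be the mean zero solution of
\[
\nabla\cdot(e^{2X_0}\nabla Y)=\Xi-\bar\Xi.
\]
The coefficient converges in $C^{1/4}$, and the right side is the divergence of a field that converges in $C^{1/4}$. By the Schauder estimate \cite{GM}, $Y$ converges in $C^{1,1/4}$. Expanding $\Delta X+|\nabla X|^2$ shows that we may take
\[
X=X_0+Y,\qquad Z=e^{-2X_0}\bar\Xi-|\nabla Y|^2.
\]

\subsubsection*{The polynomial terms}

Write $X_1=\sum_px_p\zeta_pe_p$, with standard complex Gaussians $\zeta_{-p}=\bar\zeta_p$. The coefficients $x_p$ are real and even, converge as $N\to\infty$, and satisfy $|x_p|\le C\jp{p}^{-2}$. Consider fields of the form
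\[
F=\sum_{p_1,\dots,p_n}k_N(p_1,\dots,p_n):\!\zeta_{p_1}\cdots\zeta_{p_n}\!:e_{p_1+\dots+p_n},
\]
whose kernels converge pointwise and satisfy $|k_N|\le k_*$. We say that $F$ has \emph{spectrum} $K^2\jp{l}^{-b}$ if this quantity bounds $\sum_{p_1+\dots+p_n=l}k_*^2$. Dominated convergence, hypercontractivity \cite{Ja} and Besov embedding then give the following standard fact. For $\alpha<(b-d)/2$, the field $F$ converges in $L^2(\Omega;C^\alpha)$, with norm at most $C^nK\sqrt{n!}$.

The limit depends only on the limiting kernel. All the kernels below are dominated sums of products of the $x_p$, so their limits do not depend on $\chi$. We omit constant factors in the spectra. An exponent $a+$ or $a-$ stands for every exponent slightly above or below $a$.

The field $X_1$ has spectrum $\jp{l}^{-4}$, so it converges in $C^{(2-d/2)-}$. The spectrum of $\Sigma$ is the convolution $\jp{\cdot}^{-2}*\jp{\cdot}^{-2}$. For $d=2$, this is at most $\jp{l}^{-2+}$, and $X_2$ converges in $C^{2-}$. Multiplication is continuous from $C^\alpha\times C^\beta$ to $C^{\min(\alpha,\beta)}$ if $\alpha+\beta>0$. Hence all the products in \eqref{eq:Xi} converge when $d=2$.

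From now on $d=3$. Then $\Sigma$ has spectrum $\jp{l}^{-1}$ and $\nabla X_2$ has spectrum $\jp{l}^{-3}$, so $X_2$ converges in $C^{1-}$. The fourth chaos component of $|\nabla X_2|^2$ has spectrum $\jp{\cdot}^{-3}*\jp{\cdot}^{-3}\le C\jp{l}^{-3+}$. By the Cauchy--Schwarz inequality, the kernel of its second chaos component is bounded by
\[
\frac C{\jp{p_1}\jp{p_2}}\sum_p\frac1{\jp{p}^2\jp{p_1+p}\jp{p_2-p}}\le\frac C{\jp{p_1}^{3/2}\jp{p_2}^{3/2}}.
\]
This gives the same spectrum. Thus $|\nabla X_2|^2-\E|\nabla X_2|^2$ converges in $C^{0-}$, and so does the first term of \eqref{eq:Xi}.

\subsubsection*{The exponential term}

It remains to show that $\nabla\cE\cdot\nabla X_2$ converges in $C^{-1/2-}$. Let $\diamond$ be the Wick product, and let $R=\sum_px_p^2e_p$ be the covariance of $X_1$. For a polynomial functional $F$ of $X_1$, we have Gjessing's translation formula
\[
\cE(x)\diamond F(X_1)=\cE(x)\,F\big(X_1-2R(\cdot-x)\big).
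\]
It is immediate when $F$ is the exponential of a linear functional, and follows for polynomials by differentiation. Since $R$ is even, both $\nabla R$ and $\nabla(1-\Delta)^{-1}|\nabla R|^2$ vanish at the origin. Therefore
\[
\cE\diamond\Sigma=\cE\Sigma,\qquad\cE\diamond\nabla X_2=\cE(\nabla X_2-\Theta),
\]
where
\[
\Theta=-4i\sum_lx_l\zeta_le_l\sum_px_p^2\frac{(p\cdot l)(p+l)}{\jp{p+l}^2}.
\]
We take the divergence of the second identity and use $\Delta X_2=X_2-\Sigma$. The terms with $\Sigma$ cancel, and we are left with
\begin{equation}\label{eq:wick}
\nabla\cE\cdot\nabla X_2=\nabla\cE\diamond\nabla X_2+\nabla\cdot(\cE\Theta)+\cE\diamond X_2-\cE X_2.
\end{equation}
The kernel of $\Theta$ is bounded by
\[
C\jp{l}^{-1}\sum_p\jp{p}^{-3}\jp{p+l}^{-1}\le C\jp{l}^{-2+}.
\]
So $\Theta$ converges in $C^{1/2-}$, and $\nabla\cdot(\cE\Theta)$ converges in $C^{-1/2-}$.

For the Wick products, expand
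\[
\cE=e^{2R(0)}\sum_{n\ge0}\frac{2^n}{n!}:\!X_1^n\!:.
\]
Since $\jp{\cdot}^{-4}*\jp{\cdot}^{-4}\le C\jp{\cdot}^{-4}$, the field $:\!X_1^n\!:$ has spectrum $C^n\jp{l}^{-4}$. The spectrum of a Wick product is the convolution of the two spectra. Hence the $n$th terms of $\nabla\cE\diamond\nabla X_2$ and of $\cE\diamond X_2$ have spectrum $C^n(n!)^{-2}\jp{l}^{-2+}$. They converge in $L^2(\Omega;C^{-1/2-})$ with norms at most $C^{n+1}\sqrt{(n+2)!}/n!$, and these bounds are summable in $n$. Thus every term on the right side of \eqref{eq:wick} converges in $C^{-1/2-}$, which completes the proof of Lemma~\ref{lem:frozen}.~$\Box$

\end{document}
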